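# Tight-Binding Crystals and the Anderson Transition without Magnetic Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension three and higher, a particle in a random potential is expected to be localized at some energies and mobile at others. For the continuum Anderson model with continuously distributed couplings, localization is well understood, but proofs of delocalization have required a magnetic field.

We prove a dynamical localization–delocalization transition with no magnetic field, in every dimension $d\ge4$, for a suitable periodic background. Given an Anderson potential whose couplings have a bounded, compactly supported density, we construct a crystal of identical radial wells in which the bottom of the spectrum is localized, while the $p$-th moment of the position of a low-energy wave packet grows at least like $T^{p/d-3}$. If the crystal fills a half-space, every energy in an interval is delocalized, whatever the law of the bounded couplings. We design the crystal at the tight-binding level to have a non-zero second Chern number, and carry this number to the continuum by norm resolvent convergence. A resampling argument then converts it into a lower bound on transport.

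## 1 Introduction

The theory of localization began in 1958, when Anderson [A] argued that a random potential can stop the spreading of a quantum particle. The scaling theory of [AALR] predicts that for $d\ge3$ localized and mobile states coexist in the spectrum of one operator, separated by a *mobility edge*. The localized half of this picture is well established; see [FS] for the lattice and [CH, GK1, GK3] for the continuum. This paper concerns the other half, in the continuum.

### 1.1 The continuum Anderson Hamiltonian

The model is
$$
H_\omega=-\Delta+V(x)+\sum_{j\in\mathbb Z^d}\omega_j\,u(x-j)\qquad\text{on }L^2(\mathbb R^d).\tag{1.1}
$$
Here $V$ is real and periodic, $u\ge0$ is non-zero and compactly supported, and the $\omega_j$ are bounded, independent and identically distributed. To our knowledge, it has been open whether there is *any* choice of $d$, $V$, $u$ and a bounded density for $\omega_j$ such that localization fails at some energy.

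Delocalization is known in related settings, including trees [Kl1], potentials that decay at infinity [B], and exceptional energies of one-dimensional models whose couplings take two values [DLS]. On $\mathbb R^d$, diffusion has been derived up to long but finite times in a weak-coupling limit [ESY].

The closest result is that of Germinet, Klein and Schenker [GKS], which builds on [BES]. For the two-dimensional random *Landau* Hamiltonian, they show that the jump of the Hall conductance forces the $p$-th moment to grow at least like $T^{p/4-6}$. Panati, Rojas-Molina and Rossi [PRR] have recently proved dynamical delocalization for two-dimensional Chern insulators. For matrix-valued lattice models, higher Chern numbers are also known to obstruct localization, in the bulk and at a boundary [PLB, PS].

The operator (1.1) is real, so its Hall conductance vanishes. Reality does allow a *second* Chern number once $d\ge4$ [Ki], and real hopping models with this invariant have been proposed [Pr]. Two things are needed to use it for (1.1). It must be realized by a scalar potential, and it must be shown to force transport. For $d\ge5$ it is only a weak invariant, and the index theorem of [PLB] does not cover it.

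### 1.2 Main results

#### 1.2.1 A topological crystal without magnetic field: Theorem 3.1

For $d\ge4$ we find a periodic arrangement of identical radial wells such that $-\Delta+V$ has a spectral gap below which the second Chern number is non-zero. The gap can be made as wide as desired.

#### 1.2.2 The transition in the bulk: Theorem 3.2 and Corollary 3.3

With this background, (1.1) has a delocalized energy below the gap, and it is localized at the bottom of its spectrum. We obtain the transport exponent $1/d$. This is twice the exponent $1/(2d)$ given by the criterion of [GK2], on which [GKS] relies. At weak disorder, the background can be taken of the same order as the disorder. For suitable $u$, it can be dropped altogether.

#### 1.2.3 An interval of delocalized energies at an edge: Theorem 3.4

Let the crystal fill a half-space, with disorder throughout $\mathbb R^d$. Then every energy in a fixed interval is delocalized, with exponent at least $1/(d-1)$. No regularity of the law is needed, so Bernoulli couplings are included.

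**Remark.** As in [GKS], delocalization is meant in the dynamical sense. We do not prove that there is continuous spectrum, and in the bulk we do not show that the delocalized energies fill an interval. The method does not reach $d=3$, where the Bloch bundles of real operators are trivial [Pa].

### 1.3 Discussion of the proofs

We start from the idea of Shapiro and Weinstein [SW], which builds on [FLW]. One projects a Hamiltonian with deep wells onto its atomic orbitals, orthonormalizes them with the Gramian, and removes the remaining states by an energy estimate and a Schur complement. The resulting norm resolvent convergence preserves topological indices. In [SW] this justifies the use of discrete models for the quantum Hall effect.

We use it as a method of construction. We choose the atomic centers so that the *discrete* model has the invariant we want, and the continuum operator inherits it. Identical non-magnetic atoms only produce adjacency matrices of subsets of $\mathbb Z^d$. We show that these can simulate a lattice Dirac operator exactly at one energy.

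For the transport bound, suppose that wave packets stay within distance $r$ up to time $T$, where $r^d\ll T$. The Fermi projection, smoothed on the energy scale $1/T$, then has range $r$. On a torus of side comparable to $r$, it is also close to a projection with high probability. It therefore has a Chern number, defined through twisted boundary conditions as in [NTW].

Resampling the disorder on half of the torus does not change this number. After two resamplings we reach an independent sample, so the number has a single typical value. This value cannot depend on the energy. Yet it is zero below the spectrum and non-zero in the gap. The argument uses neither multiscale analysis nor an index theorem.

### 1.4 Outline and further directions

Section 2 sets up the framework, and Section 3 states the theorems. Section 4 constructs the atomic centers, and Section 5 carries out the tight-binding reduction. Section 6 studies finite-range approximations of the Fermi projection. Section 7 proves delocalization.

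Three questions remain:

1. Does the edge operator have continuous spectrum?
2. Does the bulk theorem hold for Bernoulli couplings?
3. Can the same plan be carried out for $d=3$ with spin–orbit coupling and a $\mathbb Z_2$ invariant?

### 1.5 Notation and a lemma

We write $\mathbf 1_A$ for the indicator of $A$, and $\chi_j$ for that of $j+[0,1)^d$. The trace and Hilbert–Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$, and $\langle s\rangle=(1+|s|^2)^{1/2}$. Potentials and cutoff functions are real, and $H[U]:=-\Delta+U$. We often use the Schur test: a block matrix with $\|A_{b'b}\|\le a(b'-b)$ has norm at most $\sum_ba(b)$.

**Lemma 1.1.** *Let $f\in C_c^\infty(\mathbb R)$, let $U,U'$ be bounded potentials, and let $\operatorname{dist}(A,B)\ge s\ge1$. The following hold, with constants that depend on the potentials only through a bound on their sup norms.*

*(a) $\|\mathbf 1_Af(H[U])\mathbf 1_B\|\le C_Ns^{-N}$ for all $N$.*

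*(b) If $U=U'$ outside $A$, then $\|(f(H[U])-f(H[U']))\mathbf 1_B\|\le C_Ns^{-N}$ for all $N$.*

*(c) $\|f(H[U])\chi_j\|_1\le C$.*

*Proof.* Write $H=H[U]$. For bounded $z$, the Combes–Thomas estimate gives
$$\|\mathbf 1_A(H-z)^{-1}\mathbf 1_B\|\le C|\operatorname{Im}z|^{-1}e^{-cs|\operatorname{Im}z|}.$$
Inserting this in the Helffer–Sjöstrand formula gives (a), and together with the resolvent identity it gives (b). For (c), note that $f(H)e^{H}$ is bounded and
$$e^{-H}\chi_j=\big(e^{-H/2}\langle x-j\rangle^{-d}\big)\big(\langle x-j\rangle^{d}e^{-H/2}\chi_j\big).$$
Both factors are Hilbert–Schmidt, by the Gaussian bound on the heat kernel. ∎

## 2 Mathematical framework

Throughout, $d\ge4$.

### 2.1 A single atom

Fix a radial $v_0\in C_c^\infty(\mathbb R^d)$ with $v_0\le0$, supported in $\{|x|\le\frac18\}$. Assume that its minimum $-1$ is attained only at the origin and is non-degenerate. Let $\varphi>0$ be the normalized ground state of $-\Delta+\lambda^2v_0$, and let $-\kappa^2$ be its energy. The function $\varphi$ is radial.

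By the harmonic approximation [Si], $\kappa/\lambda\to1$ as $\lambda\to\infty$, and there is $c>0$ such that for large $\lambda$
$$
-\Delta+\lambda^2v_0+\kappa^2\ \ge\ c\lambda\,\big(1-|\varphi\rangle\langle\varphi|\big).\tag{2.1}
$$

### 2.2 The crystal and its tight-binding model

For $\mathbb G\subset\mathbb Z^d$ put
$$
H^\lambda=-\Delta+\lambda^2V_{\mathbb G}+\kappa^2,\qquad V_{\mathbb G}=\sum_{m\in\mathbb G}v_0(\cdot-m).
$$
Let $\mathsf A_{\mathbb G}$ be the adjacency matrix on $\ell^2(\mathbb G)$, in which two points are joined if their distance is $1$. The tight-binding Hamiltonian is $H^{\rm TB}=-\mathsf A_{\mathbb G}$.

### 2.3 The second Chern number

Let $A$ be a bounded $L\mathbb Z^d$-periodic operator such that $\|\chi_iA\chi_j\|$ decays faster than any power of $|i-j|$. Fix a cube $Q$ of side $L$, and let $(\tau_a\psi)(x)=\psi(x+a)$. The Floquet fibers
$$
A(\theta)=\sum_{n\in\mathbb Z^d}e^{-in\cdot\theta}\,\mathbf 1_Q\tau_{Ln}A\mathbf 1_Q
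$$
act on $L^2(Q)$, are smooth in $\theta$, and satisfy $\|A(\theta)\|\le\|A\|$. We restrict $\theta$ to $\mathbb T^4\times\{0\}\subset\mathbb T^d$. For a projection $P$ with fibers of finite rank, set
$$
\operatorname{Ch}_L(P)=-\frac1{8\pi^2}\int_{\mathbb T^4}\operatorname{Tr}P(\theta)\,\big(dP(\theta)\big)^4\ \in\ \mathbb Z .
$$
The same definition applies to periodic matrices.

This number is the integral of the second Chern character of the bundle $\operatorname{Ran}P(\theta)$. It depends only on the isomorphism class of the bundle, and in particular not on $Q$. It is additive, agrees for projections at distance less than $1$, and vanishes for bundles pulled back from $\mathbb T^3$. Moreover,
$$
\operatorname{Ch}_{NL}(P)=N^{d-4}\operatorname{Ch}_L(P),\qquad N\in\mathbb N.\tag{2.2}
$$
Indeed, enlarging the cell pushes the bundle forward under $\theta\mapsto N\theta$, and the preimage of $\mathbb T^4\times\{0\}$ consists of $N^{d-4}$ parallel four-tori.

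### 2.4 Disorder and transport

**Assumption 2.1.** The random potential is $W_\omega(x)=\sum_{j\in\mathbb Z^d}u(\omega_j,x-j)$. The $\omega_j$ are i.i.d. with values in some measurable space. The function $u$ is measurable and vanishes for $|x|>R$. Finally, $\|W_\omega\|_\infty\le w$ for every $\omega$.

This includes the random potential in (1.1). For a bounded $\mathbb Z^d$-periodic $V$, let $H_\omega=H[V+W_\omega]$, with almost sure spectrum $\Sigma$. Its integrated density of states is
$$\mathcal N(E)=\mathbb E\operatorname{Tr}\chi_0\mathbf 1_{(-\infty,E]}(H_\omega)\chi_0 ,$$
which grows at most polynomially. For an energy cutoff $\eta$ and $p>0$, define
$$
M_p(\eta,T)=\frac1T\int_0^T\mathbb E\,\big\||x|^{p/2}e^{-itH_\omega}\eta(H_\omega)\chi_0\big\|_2^2\,dt .
$$
For $\eta\in C_c^\infty$ this is finite and grows at most polynomially in $T$ [GK2].

An energy $E$ is *localized* if, for some $\eta\in C_c^\infty$ equal to $1$ near $E$, we have $\sup_TM_p(\eta,T)<\infty$ for all $p$. Otherwise $E$ is *delocalized*. The delocalized energies form a closed subset of $\Sigma$. We denote its infimum by $E_{\rm mob}$.

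For the edge geometry, write $x=(x_1,y)$ and set
$$H^\sharp_\omega=H[V\mathbf 1_{\{x_1\ge0\}}+W_\omega].$$
Let $\chi^\sharp$ be the indicator of the column $\mathbb R\times[0,1)^{d-1}$. Spreading along the edge is measured by
$$
M^\sharp_p(\eta,T)=\frac1T\int_0^T\mathbb E\,\big\||y|^{p/2}e^{-itH^\sharp_\omega}\eta(H^\sharp_\omega)\chi^\sharp\big\|_2^2\,dt .
$$

## 3 Main theorems

**Theorem 3.1 (A non-magnetic topological crystal).** *Let $d\ge4$ and $w>0$. There are an even, smooth, $\mathbb Z^d$-periodic potential $V$ and an energy $E_*<0$ such that*
$$
\operatorname{dist}\big(E_*,\ \sigma(H[V])\cup[0,\infty)\big)\ge w+1,\qquad \operatorname{Ch}_1\big(\mathbf 1_{(-\infty,E_*)}(H[V])\big)\ne0 .
$$
*The potential $V$ is a sum of disjointly supported translates of one radial well.*

In what follows, $V$ and $E_*$ are those of Theorem 3.1. They depend only on $d$ and $w$. Put $I_*=(E_*-1,E_*+1)$. If $\|W\|_\infty\le w$, neither $H[V+W]$ nor $H[W]$ has spectrum in $I_*$.

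### 3.1 Bulk geometry

**Theorem 3.2 (Delocalization in the bulk).** *Let Assumption 2.1 hold, and suppose that $\mathcal N$ is locally Hölder continuous of order $\alpha\in(0,1]$.*

*(a) For every $p>0$ there is $c>0$ such that, for all large $T$,*
$$
M_p(\mathbf 1_{(-\infty,E_*)},T)\ \ge\ c\,T^{\alpha p/d-\alpha-2}.
$$

*(b) There are $E_c\in\Sigma\cap(-\infty,E_*)$ and times $T_n\to\infty$ with the following property. For every $p>0$ and every $\eta\in C_c^\infty$ equal to $1$ near $E_c$, there is $c>0$ such that $M_p(\eta,T_n)\ge c\,T_n^{\alpha p/d-\alpha-2}$ for large $n$. In particular, $E_c$ is delocalized.*

*(c) Let $k\ge0$ and $N>k+2d+d/\alpha$. Almost surely,*
$$
\sup_{t,i,j}\ \langle j\rangle^{-k}\langle i-j\rangle^{N}\big\|\chi_ie^{-itH_\omega}\mathbf 1_{(-\infty,E_*)}(H_\omega)\chi_j\big\|=\infty .
$$

Part (c) shows that the failure of localization is not caused by rare samples.

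**Corollary 3.3 (The Anderson transition).** *Let $d\ge4$ and $W_\omega=\sum_j\omega_ju(\cdot-j)$. Suppose that $u\ge0$ is bounded, compactly supported, and bounded away from zero on some ball. Suppose that the $\omega_j$ are i.i.d. with a bounded, compactly supported density.*

*(a) There is a smooth $\mathbb Z^d$-periodic $V$ for which (1.1) satisfies*
$$\inf\Sigma<E_{\rm mob}<\infty,$$
*together with the conclusions of Theorem 3.2 for $\alpha=1$.*

*(b) For $0<\varepsilon\le1$, the same holds for $-\Delta+V_\varepsilon+\varepsilon W_\omega$ with a smooth periodic $V_\varepsilon$ satisfying $\|V_\varepsilon\|_\infty\le C\varepsilon$. Here the $\chi_j$ refer to period cells of $V_\varepsilon$.*

*(c) There are $0\le u\in C_c^\infty(\mathbb R^d)$ and $a>0$ such that the same holds with $V=0$ and $\omega_j$ uniform on $[1-a,1+a]$.*

### 3.2 Edge geometry

**Theorem 3.4 (An interval of delocalized energies).** *Let Assumption 2.1 hold. Let $\eta\in C_c^\infty(I_*)$ be equal to $1$ on some open interval. For every $p>0$ there is $c>0$ such that, for all large $T$,*
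$$
M_p^\sharp(\eta,T)\ \ge\ c\,T^{p/(d-1)-3}.
$$

## 4 Construction of the atomic centers

**Proposition 4.1.** *There are an even integer $K$ and a $K\mathbb Z^d$-periodic set $\mathbb G=-\mathbb G\subset\mathbb Z^d$ such that $-1\notin\sigma(H^{\rm TB})$ and*
$$\operatorname{Ch}_K\big(\mathbf 1_{(-\infty,-1)}(H^{\rm TB})\big)=\pm4 .$$

*Proof.* For an invertible, self-adjoint, periodic matrix $B$ of finite range, let $\nu(B)$ be the Chern number of its negative spectral projection. We use two facts.

First, $\nu(Z^*BZ)=\nu(B)$ if $Z$ is periodic, of finite range and invertible. Indeed, $Z(\theta)$ maps the negative spectral subspace of $(Z^*BZ)(\theta)$ onto a maximal subspace on which $B(\theta)$ is negative definite. That subspace projects isomorphically onto the negative spectral subspace of $B(\theta)$.

Second, $\nu(B)=0$ if $B$ is a periodic direct sum of finite matrices. If each summand is assigned to one cell, the fibers do not depend on $\theta$.

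*Step 1: a real integer matrix.* Let $\Gamma_1,\dots,\Gamma_5$ be anticommuting Hermitian $4\times4$ matrices with $\Gamma_j^2=1$ and entries in $\{0,\pm1,\pm i\}$. Consider the lattice Dirac operator of [QHZ] on $\ell^2(\mathbb Z^d;\mathbb C^4)$, with fibers
$$
D(\theta)=2\sum_{j=1}^5n_j(\theta)\Gamma_j,\qquad n(\theta)=\Big(\sin\theta_1,\dots,\sin\theta_4,\ 3-\sum_{j=1}^4\cos\theta_j\Big).
$$
The vector $n$ never vanishes. The map $n/|n|:\mathbb T^4\to S^4$ takes the value $(0,0,0,0,-1)$ only at $\theta=0$, which is a regular point, so it has degree $\pm1$. The negative bundle of $D$ is the pullback of the quaternionic Hopf bundle under this map. Hence $\nu(D)=\pm1$.

The entrywise conjugate $\overline D$ has fibers $\overline{D(-\theta)}$. Conjugating a bundle preserves its second Chern character, and $\theta\mapsto-\theta$ preserves the orientation of $\mathbb T^4$. Thus $\nu(\overline D)=\nu(D)$. The real symmetric matrix
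$$
h=\begin{pmatrix}\operatorname{Re}D&-\operatorname{Im}D\\ \operatorname{Im}D&\operatorname{Re}D\end{pmatrix},
$$
with real and imaginary parts taken entrywise, is equivalent to $D\oplus\overline D$ by a constant unitary. So $\nu(h)=\pm2$. The entries of $h$ are integers, and its diagonal entries are even.

*Step 2: a graph.* Write the quadratic form of $h$, on real vectors, as a translation-invariant sum of monomials $\pm2\psi_a\psi_{a'}$. Repetitions and $a=a'$ are allowed. Let $n_0$ bound the number of occurrences of any one index.

Replace each index $a$ by a path
$$a_1,\ z_1,\ a_2,\ z_2,\ \dots,\ z_{2n_0-1},\ a_{2n_0},$$
and attach a leaf $\hat x$ to each vertex $x$ of the path. For each monomial $\pm2\psi_a\psi_{a'}$, add an edge from some $a_i$ to some $a'_j$ such that $(-1)^{i+j}$ is the sign of the monomial. We call these edges links. Each path has $n_0$ vertices $a_i$ of each parity. We can therefore choose the links in a translation-invariant way, using each $a_i$ at most once.

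This gives a simple $\mathbb Z^d$-periodic graph $X$ of degree at most $4$. Using the same letter for a vertex and its variable, the quadratic form of $1+\mathsf A_X$ is
$$
\sum_x(x+\hat x)^2+2\sum_{a,i}z_i(a_i+a_{i+1})+2\sum_{\rm links}a_ia'_j .
$$
On each path put $\psi_a=a_1$ and $s_i=a_i+a_{i+1}$. Then $a_i$ equals $(-1)^{i-1}\psi_a$ plus a linear combination of the $s$ variables. The last sum becomes
$$\langle\psi,h\psi\rangle+2\sum_{a,i} s_i\Lambda_i,$$
where each $\Lambda_i$ is a finite linear combination of the $\psi$ and $s$ variables, chosen compatibly with translations.

The change to the variables $\psi_a$, $s_i$, $z_i+\Lambda_i$ and $x+\hat x$ is periodic, of finite range and invertible. It turns $1+\mathsf A_X$ into the direct sum of $h$ with copies of $(1)$ and $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Hence $1+\mathsf A_X$ is invertible and $\nu(1+\mathsf A_X)=\pm2$.

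*Step 3: placing the graph in $\mathbb Z^d$.* We draw $X$ periodically in $\mathbb R^d$, without crossings, so that each edge is a polygon with rational corners and sides parallel to the axes. To do so, place the vertex orbits at rational points that are distinct modulo $\mathbb Z^d$. Start the edges at each vertex along different axes, and complete them to polygons in general position. Since $d\ge3$, their images in $\mathbb R^d/\mathbb Z^d$ have no crossings. Then replace each polygon by a sufficiently fine staircase.

The sum set $X+X$ of this drawing is closed and has dimension at most two. After a rational translation of the drawing, we may therefore assume $X\cap(-X)=\emptyset$.

Dilate by $K$, twenty times a common denominator of all corners. The integer points of the dilated drawing, joined when at distance one, form a subdivision of $X$. Inside a long straight side in direction $e$, replace a point $x$ by the three points
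$$x-e+e',\qquad x+e',\qquad x+e+e',$$
where $e'$ is another coordinate vector. This detour lengthens the edge by two and creates no other adjacencies. With at most two well-separated detours per edge, inserted periodically, we make the number of interior vertices of every edge a multiple of $3$.

Call the resulting set $\mathbb G_0$. It is at distance greater than one from $-\mathbb G_0$.

*Step 4: eliminating the interior vertices.* On the $\ell$ interior vertices of an edge, $1+\mathsf A_{\mathbb G_0}$ restricts to the tridiagonal matrix $T_\ell$ whose three diagonals consist of ones. Its determinant satisfies $\delta_\ell=\delta_{\ell-1}-\delta_{\ell-2}$, with $\delta_0=\delta_1=1$. When $3$ divides $\ell$, this gives $\delta_\ell=(-1)^\ell$ and $\delta_{\ell-1}=0$. Hence
$$
(T_\ell^{-1})_{11}=(T_\ell^{-1})_{\ell\ell}=0,\qquad (T_\ell^{-1})_{1\ell}=(-1)^{\ell+1}/\delta_\ell=-1 .
$$
The Schur complement with respect to all interior vertices is therefore exactly $1+\mathsf A_X$. So $1+\mathsf A_{\mathbb G_0}$ is congruent to $(1+\mathsf A_X)\oplus\bigoplus T_\ell$. It is invertible and has $\nu=\pm2$.

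The set $-\mathbb G_0$ gives the same number, again because $\theta\mapsto-\theta$ preserves orientation. For $\mathbb G=\mathbb G_0\cup(-\mathbb G_0)$ we obtain $\nu(1+\mathsf A_{\mathbb G})=\pm4$. Finally, the $K\mathbb Z^d$-periodic sign $(-1)^{m_1+\dots+m_d}$ conjugates $1+\mathsf A_{\mathbb G}$ to $1-\mathsf A_{\mathbb G}=H^{\rm TB}+1$. ∎

## 5 Tight-binding reduction and the proof of Theorem 3.1

The convergence theorem of [SW] is stated for two-dimensional magnetic crystals, with a remark that the scheme applies more widely. We prove the version we need by their method. The set $\mathbb G$ is that of Proposition 4.1.

**Proposition 5.1.** *For large $\lambda$ there are $\rho>0$ and a periodic isometry $J:\ell^2(\mathbb G)\to L^2(\mathbb R^d)$ with smooth fibers such that*
$$
\big\|(\rho^{-1}H^\lambda-z)^{-1}-J(H^{\rm TB}-z)^{-1}J^*\big\|\longrightarrow0\qquad(\lambda\to\infty).
$$
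*For each $a>0$, the resolvent exists for large $\lambda$, and the convergence is uniform, on the set*
$$\{z:\ \operatorname{Re}z\le0,\ \operatorname{dist}(z,\sigma(H^{\rm TB}))\ge a\}.$$

*Proof.* In this proof, $A\preceq B$ means $A\le\lambda^CB$ for some $C$ and all large $\lambda$.

*Step 1: the orbitals.* Let $Y$ be the Green function of $-\Delta+\kappa^2$. For $\kappa|x|\ge1$ it is comparable to $\kappa^{(d-3)/2}|x|^{-(d-1)/2}e^{-\kappa|x|}$.

Suppose that $(-\Delta+\kappa^2)f=0$ near $\{|x|\le\frac18\}$. Then the spherical means of $f$ equal $f(0)$ times a fixed positive function of the radius. Since $v_0\varphi$ is radial, there is $\gamma=\gamma(\lambda)>0$, independent of $f$, such that
$$
-\lambda^2\int v_0\varphi f=\gamma f(0).\tag{5.1}
$$
Taking $f=Y(\cdot-x)$ gives $\varphi(x)=\gamma Y(x)$ for $|x|>\frac18$. Since $\|\varphi\|=1$, it follows that $\gamma\preceq e^{\kappa/8}$. Define the hopping coefficient $\rho=\gamma^2Y(e_1)$. Then
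$$\gamma^2e^{-\kappa}\preceq\rho\preceq e^{-3\kappa/4}.$$

Put $\varphi_m=\varphi(\cdot-m)$, and define $\Phi:\ell^2(\mathbb G)\to L^2$ by $\Phi\delta_m=\varphi_m$. Fix $s>\frac18$. By the Schur test, any operator $\Psi$ with $|\Psi\delta_m|\le\mathbf 1_{\{|x-m|\ge s\}}\varphi_m$ for all $m$ satisfies
$$
\|\Psi\|\preceq\gamma e^{-\kappa s}.\tag{5.2}
$$
Take $s=\frac14$. Up to an operator of norm $o(1)$, the orbitals then have disjoint supports and norm $1-o(1)$. So the Gramian satisfies $\|\Phi^*\Phi-1\|\to0$. Set
$$J=\Phi(\Phi^*\Phi)^{-1/2},\qquad\Pi=JJ^* .$$

*Step 2: matrix elements.* Let $\Psi\delta_m$ be the restriction of $\varphi_m$ to the wells other than the one at $m$. Then $H^\lambda\Phi=\lambda^2V_{\mathbb G}\Psi$. By (5.2) with $s=\frac78$,
$$\|\Psi\|^2\preceq\rho\,e^{-3\kappa/4}.$$
Applying (5.1) in the well at $n$, with $f=\varphi_m$, we find
$$
\langle\varphi_n,H^\lambda\varphi_m\rangle=-\gamma^2Y(n-m)\mathbf 1_{n\ne m}+\lambda^2(\Psi^*V_{\mathbb G}\Psi)_{nm}.
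$$
The sum of $Y(n)$ over $n\in\mathbb Z^d$ with $|n|\ge\sqrt2$ is $o(Y(e_1))$. Therefore
$$
\|\rho^{-1}J^*H^\lambda J-H^{\rm TB}\|\to0,\qquad\|H^\lambda\Pi\|^2=o(\rho).\tag{5.3}
$$

*Step 3: the energy estimate.* Choose a smooth periodic partition of unity $\Theta_\infty^2+\sum_{m\in\mathbb G}\Theta_m^2=1$, independent of $\lambda$. We take $\Theta_m$ supported in $\{|x-m|<\frac12\}$ and equal to $1$ on $\{|x-m|\le\frac14\}$. The IMS formula, (2.1) and $\kappa^2\ge c\lambda$ give
$$
\langle\psi,H^\lambda\psi\rangle\ge c\lambda\Big(\|\psi\|^2-\sum_m|\langle\Theta_m\varphi_m,\psi\rangle|^2\Big)-C\|\psi\|^2 .
$$
If $\Pi\psi=0$, we may replace $\Theta_m$ by $1-\Theta_m$ in the sum. By (5.2), the sum is then $o(1)\|\psi\|^2$. Thus $\Pi^\perp H^\lambda\Pi^\perp\ge1$ on $\operatorname{Ran}\Pi^\perp$ for large $\lambda$.

*Step 4: the Schur complement.* Decompose $\rho^{-1}H^\lambda-z$ according to $\Pi$ and $\Pi^\perp$. For $\operatorname{Re}z\le0$, the lower right block has an inverse of norm at most $\rho$. The off-diagonal blocks have norm $o(\rho^{-1/2})$ by (5.3). The Schur complement is therefore $J(H^{\rm TB}-z)J^*+o(1)$, which is uniformly invertible on $\operatorname{Ran}\Pi$ for the stated $z$. Its inverse is the upper left block of the resolvent. The other three blocks are $o(\rho^{1/2})$. ∎

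*Proof of Theorem 3.1.* Fix $\lambda$ large. By Proposition 5.1, $-\rho\notin\sigma(H^\lambda)$, and $\rho^{-1}H^\lambda$ has no spectrum below $-2d-1$. The Riesz formula gives
$$
\big\|\mathbf 1_{(-\infty,-\rho)}(H^\lambda)-J\,\mathbf 1_{(-\infty,-1)}(H^{\rm TB})J^*\big\|<1 .
$$
By Proposition 4.1, the first projection has $\operatorname{Ch}_K=\pm4$. For $N\in\mathbb N$, put
$$
V(x)=(NK\lambda)^2\,V_{\mathbb G}(NKx),\qquad E_*=-(NK)^2(\kappa^2+\rho).
$$
This dilation multiplies all energies by $(NK)^2$, so the distance condition holds for large $N$. By (2.2), the Chern number with respect to $\mathbb Z^d$ is $\pm4N^{d-4}$. ∎

## 6 Finite-range approximations of the Fermi projection

From now on, all potentials are bounded by $\|V\|_\infty+w$. Put $E_0=-\|V\|_\infty-w-1$. All spectra then lie in $[E_0+1,\infty)$, and $I_*\subset[E_0,0]$.

We use a time $T\ge1$ and an integer length $r\ge R+1$. Constants do not depend on $T$, $r$, the energy $E$ or the realization of the potential.

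### 6.1 The approximation

Fix a Schwartz function $\phi\ge0$ with $\int\phi=1$ and $\operatorname{supp}\hat\phi\subset[-1,1]$. For $E\in[E_0,0]$ define
$$g_E(s)=\int_{E_0}^ET\phi\big(T(s-s')\big)\,ds' .$$
Then $0\le g_E\le1$, $g_{E_0}=0$, and $\|g_E-g_{E'}\|_\infty\le CT|E-E'|$. Moreover,
$$
0\le g_E(s)-g_E(s)^2\le\big|g_E(s)-\mathbf 1_{(-\infty,E)}(s)\big|\le C_N\langle T(s-E)\rangle^{-N}\qquad(s\ge E_0+1),\tag{6.1}
$$
$$
|\hat g_E(t)|\le C\langle t\rangle^{-1}\mathbf 1_{[-T,T]}(t).\tag{6.2}
$$

Divide $\mathbb R^d$ into blocks $B_b=rb+[0,r)^d$, $b\in\mathbb Z^d$, with indicators $\mathbf 1_b$. Write $b\sim b'$ if $|b-b'|_\infty\le1$, and let $B_b^+=\bigcup_{b'\sim b}B_{b'}$. For a potential $U$, define
$$
S_E(U)=\sum_{b\sim b'}\mathbf 1_{b'}\;g_E\Big(H\big[U\mathbf 1_{B_b^+\cup B_{b'}^+}\big]\Big)\;\mathbf 1_b .
$$
This operator is self-adjoint, and its blocks are compact with norm at most $1$. Its error on the block $b$ is
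$$
\mathcal E_b(E,U)=\big\|\big(S_E(U)-g_E(H[U])\big)\mathbf 1_b\big\|\le3^d+1 .
$$

Write $S=S_E(U)$ and $G=g_E(H[U])$. The identity
$$S^2-S=(S-G)S+(G-1)(S-G)+G^2-G$$
gives
$$
\|(S^2-S)\mathbf 1_b\|\le C\sum_{b'\sim b}\mathcal E_{b'}(E,U)+\|(G^2-G)\mathbf 1_b\| .\tag{6.3}
$$
The left side of (6.3) depends only on the restriction of $U$ to the cube $\widetilde B_b$ of side $7r$ concentric with $B_b$.

**Lemma 6.1 (The error is controlled by transport).** *Let $I\subset[E_0,0]$ be a compact interval, and let $\eta\in C_c^\infty$ be equal to $1$ near $I$. With $H=H[U]$, put*
$$\ell_b(t)=\big\|\mathbf 1_{(B_b^+)^c}\,e^{-itH}\eta(H)\mathbf 1_b\big\| .$$
*Then, for $E\in I$,*
$$
\mathcal E_b(E,U)\le C\Big(T\int_0^T\ell_b(t)^2\,dt\Big)^{1/2}+C\big(r^{-1}+T^{-1}\big).
$$

*Proof.* Write $g=g_E$. It suffices to bound
$$\mathbf 1_{(B_b^+)^c}\,g(H)\mathbf 1_b\qquad\text{and}\qquad\big(g(H')-g(H)\big)\mathbf 1_b,$$
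where $H'=H[U']$ and $U'=U$ on $B_b^+$.

The function $(1-\eta)\mathbf 1_{(-\infty,E)}$ is smooth and does not depend on $E\in I$. Let $f\in C_c^\infty$ agree with it on $[E_0,\infty)$. By (6.1), $g=g\eta+f+O(T^{-1})$ on $[E_0+1,\infty)$. Apply Lemma 1.1(a) to $f$, and Lemma 1.1(b) to $f$ and $\eta$. Up to $O(r^{-1}+T^{-1})$, the two operators above become
$$
\mathbf 1_{(B_b^+)^c}\,g(H)\eta(H)\mathbf 1_b\qquad\text{and}\qquad\big(g(H')-g(H)\big)\eta(H)\mathbf 1_b .
$$

Since $H$ is real, $\ell_b$ is even. By Fourier inversion and (6.2), the first operator has norm at most $C\int_0^T\ell_b$, and Cauchy–Schwarz gives the required bound.

For the second, $U'-U$ is bounded and vanishes on $B_b^+$. For $|t|\le T$, Duhamel's formula gives
$$
\big\|(e^{itH'}-e^{itH})\eta(H)\mathbf 1_b\big\|\le C\int_0^{|t|}\ell_b\le C|t|^{1/2}\Big(\int_0^T\ell_b^2\Big)^{1/2}.
$$
Finally, $\int|\hat g(t)||t|^{1/2}dt\le CT^{1/2}$ by (6.2). ∎

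### 6.2 Its Chern number

Set
$$q=7\cdot3^d,\qquad L=4(q+5)\,r .$$
Thus $L/r$ depends only on $d$. If $U$ is $L\mathbb Z^d$-periodic, then so is $S=S_E(U)$, and the Schur test gives
$$
\|S^2-S\|\le5^d\sum_{b\,:\,B_b\subset[0,L)^d}\|(S^2-S)\mathbf 1_b\| .\tag{6.4}
$$

Call $S$ *gapped* if it has no spectrum in $(\frac14,\frac34)$. This holds whenever $\|S^2-S\|\le\frac3{16}$. The fibers $S(\theta)$ are compact. So for gapped $S$, the projections $\mathbf 1_{(1/2,\infty)}(S(\theta))$ define a bundle of finite rank. We denote its Chern number by $\operatorname{Ch}(S)$.

Two gapped families at distance less than $\frac14$ have the same Chern number, because $\frac12$ stays outside the spectrum along the segment joining them. Indices of approximate projections are used in a similar way in [HL].

**Lemma 6.2 (Energies in the gap).** *Let $I\subset I_*$ be a compact interval, and let $W$ be $L\mathbb Z^d$-periodic with $\|W\|_\infty\le w$. For $U=V+W$ and for $U=W$,*
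$$\big\|S_E(U)-\mathbf 1_{(-\infty,E_*)}(H[U])\big\|\le C(r^{-1}+T^{-1})\qquad(E\in I).$$
*For large $r$ and $T$, both operators $S_E(U)$ are gapped, and*
$$\operatorname{Ch}(S_E(V+W))\ne0,\qquad\operatorname{Ch}(S_E(W))=0 .$$

*Proof.* Let $P=\mathbf 1_{(-\infty,E_*)}(H[U])$. Apply Lemma 6.1 with $\eta$ supported in $I_*$. Then $\eta(H[U])=0$, so $\ell_b=0$. By (6.1), $\|g_E(H[U])-P\|\le C/T$. The blocks of $S_E(U)-P$ with $b\sim b'$ are therefore $O(r^{-1}+T^{-1})$.

The other blocks are those of $-P$. Since $P=f(H[U])$ for a fixed $f\in C_c^\infty$, Lemma 1.1(a) bounds them by $C_N(r|b-b'|)^{-N}$. The Schur test gives the estimate.

For $U=W$ we have $P=0$. For $U=V+W$, the gap stays open along $V+sW$, $0\le s\le1$. Hence $\operatorname{Ch}_L(P)\ne0$, by (2.2) and Theorem 3.1. ∎

The next lemma is the main deterministic step. Its proof is a position-dependent version of the rotation trick of $K$-theory.

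**Lemma 6.3 (One slab determines the Chern number).** *Let $U,U'$ be $L\mathbb Z^d$-periodic potentials which agree on the slab $\{|x_1-ar|\le L/4-r\}$ for some $a\in\mathbb Z$. If $S=S_E(U)$ and $S'=S_E(U')$ are both gapped, then $\operatorname{Ch}(S)=\operatorname{Ch}(S')$.*

*Proof.* Translate so that $a=0$, and take $Q=[0,L)^d$. The fibers are block matrices indexed by $b\in\{0,\dots,L/r-1\}^d$. They couple only blocks that are neighbors modulo $L/r$. Define the depth of a block by
$$\operatorname{dep}(b)=\min(b_1,\ L/r-1-b_1).$$
Neighbors differ in depth by at most one. Two facts will be used:

- The angle $\theta_1$ occurs only in entries between two blocks of depth $0$.
- $S(\theta)$ and $S'(\theta)$ have the same entries between blocks of depth at most $q+1$. This holds because $L/4-r=(q+4)r$.

Let $\theta^0=(0,\theta_2,\theta_3,\theta_4)$, and consider the gapped families
$$
Z(\theta)=S(\theta)\oplus S'(\theta^0),\qquad Z'(\theta)=S'(\theta)\oplus S(\theta^0)
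$$
on $L^2(Q)\otimes\mathbb C^2$. Let $O$ be the unitary that acts on the block $b$ by rotating $\mathbb C^2$ through an angle depending on $\operatorname{dep}(b)$. The angle is $0$ at depths at most $1$, is $\pi/2$ at depths at least $q+1$, and is linear in between.

We compare the entries of $OZO^*$ and $Z'$ between neighbors $b,b'$.

1. *One of the blocks has depth $0$.* Both rotations are trivial, and the entries of $S$ and $S'$ agree. So the two entries are equal.
2. *One of the blocks has depth at least $q+2$.* Both angles are $\pi/2$, so conjugation interchanges the summands. Since $\theta_1$ does not occur, the two entries are equal.
3. *Both depths lie in $[1,q+1]$.* The entries of $Z$ and $Z'$ both equal $S(\theta)_{b'b}\otimes1_{\mathbb C^2}$. The angles differ by at most $\pi/(2q)$, so conjugation changes this entry by at most $\pi/(2q)$ in norm.

By the Schur test,
$$\|OZ(\theta)O^*-Z'(\theta)\|\le\frac{3^d\pi}{2q}<\frac14 .$$
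Hence $Z$ and $Z'$ have the same Chern number. The summands evaluated at $\theta^0$ give bundles pulled back from $\mathbb T^3$, which contribute zero. ∎

## 7 Proofs of delocalization

Let $\omega^L$ be the $L\mathbb Z^d$-periodic extension of $(\omega_j)_{j\in[0,L)^d}$. On each cube $\widetilde B_b$, the potentials $W_{\omega^L}$ and $W_\omega$ have the same law, because the variables involved have distinct indices modulo $L$.

### 7.1 The bulk; Theorem 3.2

Take $r=\lfloor\epsilon T^{\alpha/d}\rfloor$, where $\epsilon>0$ is fixed below. Write
$$\mathcal E(E,\omega)=\mathcal E_0(E,V+W_\omega),\qquad S_{E,\omega}=S_E(V+W_{\omega^L}).$$

*Step 1: the probability of a gap.* By stationarity, (6.1), and the Hölder continuity and polynomial growth of $\mathcal N$,
$$
\mathbb E\big\|(g_E-g_E^2)(H_\omega)\mathbf 1_b\big\|_2^2=r^d\int(g_E-g_E^2)^2\,d\mathcal N\le Cr^dT^{-\alpha}\le C\epsilon^d .
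$$
Each term on the right of (6.4) has the same law for $\omega^L$ as for $\omega$. We may therefore bound its expectation by applying (6.3) to the non-periodic potential. This gives
$$
\mathbb E\big\|S_{E,\omega}^2-S_{E,\omega}\big\|\le C_0\big(\mathbb E\,\mathcal E(E,\omega)+\epsilon^{d/2}\big),\tag{7.1}
$$
with $C_0$ independent of $E$, $T$ and $\epsilon$. Put $\delta=1/(200C_0)$, and fix $\epsilon$ with $\epsilon^{d/2}\le\delta$.

*Step 2: resampling.* We claim that for every large $T$ there is $E(T)\in[E_0,E_*]$ with
$$
\mathbb E\,\mathcal E(E(T),\omega)\ge\delta .\tag{7.2}
$$
Suppose not. By (7.1) and Markov's inequality, for each $E\in[E_0,E_*]$ the operator $S_{E,\omega}$ is gapped with probability at least $0.94$. Let $p_k(E)$ be the probability that it is gapped and has Chern number $k$.

Take independent samples $\omega,\omega'$ on $[0,L)^d$. Let $\omega''$ agree with $\omega$ for $j_1<L/2$ and with $\omega'$ for $j_1\ge L/2$. All three samples have the same law. So all three operators are gapped with probability at least $0.82$.

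The periodic potentials of $\omega$ and $\omega''$ agree on $\{|x_1-L/4|\le L/4-r\}$. Those of $\omega''$ and $\omega'$ agree on $\{|x_1-3L/4|\le L/4-r\}$. When all three operators are gapped, Lemma 6.3 shows that their Chern numbers coincide. By the independence of $\omega$ and $\omega'$,
$$
\max_kp_k(E)\ \ge\ \sum_kp_k(E)^2\ \ge\ 0.82 .
$$
Let $k(E)$ be the unique integer with $p_{k(E)}(E)>\frac12$.

For every $\omega$ we have $\|S_{E,\omega}-S_{E',\omega}\|\le CT|E-E'|$, which is less than $\frac14$ for $E'$ close to $E$. Two events of probability greater than $\frac12$ intersect, so $k(E')=k(E)$ for such $E'$. Thus $k$ is constant on $[E_0,E_*]$.

But $k(E_0)=0$, because $g_{E_0}=0$, while $k(E_*)\ne0$ by Lemma 6.2. This contradiction proves (7.2).

*Step 3: moments.* Let $I$ and $\eta$ be as in Lemma 6.1, and suppose that $E(T)\in I$. If $j\in B_0$ and $x\notin B_0^+$, then $|x-j|\ge r$. Hence
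$$
\ell_0(t)^2\le r^{-p}\sum_{j\in B_0\cap\mathbb Z^d}\big\||x-j|^{p/2}e^{-itH_\omega}\eta(H_\omega)\chi_j\big\|_2^2 .
$$
By (7.2), Lemma 6.1, Jensen's inequality and stationarity,
$$
\delta\le CT\,r^{(d-p)/2}M_p(\eta,T)^{1/2}+C(r^{-1}+T^{-1}).
$$
For large $T$ this yields
$$
M_p(\eta,T)\ge c\,r^{p-d}T^{-2}\ge c'\,T^{\alpha p/d-\alpha-2}.\tag{7.3}
$$

For (a), take $I=[E_0,E_*]$ and $\eta$ supported in $(-\infty,E_*+1)$. Then $\eta(H_\omega)=\mathbf 1_{(-\infty,E_*)}(H_\omega)$, and (7.3) holds for all large $T$.

For (b), choose $T_n\to\infty$ such that $E(T_n)$ converges, and call the limit $E_c$. If $\eta=1$ near $E_c$, then (7.3) applies at $T=T_n$ for large $n$. In particular $\eta(H_\omega)$ cannot vanish almost surely for any such $\eta$. So $E_c\in\Sigma$, and hence $E_c<E_*$.

For (c), the event that the supremum is finite is invariant under shifts, so it has probability $0$ or $1$. On this event, with $\eta$ as in (a), we have $\sup_t\ell_0(t)\le C_\omega r^{k+2d-N}$. Since $T\le Cr^{d/\alpha}$, Lemma 6.1 then gives $\mathcal E(E(T),\omega)\to0$. If the event had probability $1$, bounded convergence would contradict (7.2). ∎

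### 7.2 The transition; Corollary 3.3

We use two known results. They hold for $u$ and $\omega_j$ as in the corollary, and for any bounded background with an integer period.

- The integrated density of states is locally Lipschitz. This follows from the optimal Wegner estimate [CHK]; see [Kl2] for general bounded backgrounds.
- There is $a_0>0$ such that, on $[\inf\Sigma,\inf\Sigma+a_0]$, the spectrum is almost surely pure point with exponentially decaying eigenfunctions, and all energies are localized in the sense of Section 2.4 [CH, GK1, GK3].

For (a), choose $w\ge\sup_\omega\|W_\omega\|_\infty$ and take $V$ from Theorem 3.1. The first result allows us to apply Theorem 3.2 with $\alpha=1$, so $E_{\rm mob}\le E_c$. The second gives $E_{\rm mob}>\inf\Sigma$.

For (b), let $s=\lfloor\varepsilon^{-1/2}\rfloor$ and $V_\varepsilon=s^{-2}V(\cdot/s)$, with the same $V$. Then $\|V_\varepsilon\|_\infty\le4\varepsilon\|V\|_\infty$. A dilation turns the operator into
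$$s^{-2}\big(-\Delta+V+s^2\varepsilon\,W_\omega(s\,\cdot)\big).$$
Group the couplings into cubes of side $s$. Since $s^2\varepsilon\le1$, the dilated random potential satisfies Assumption 2.1, and the argument for (a) applies.

For (c), take $V$ for $w=1$, and let $C_1=\|V\|_\infty+1$. Choose $0\le\zeta\in C_c^\infty$ with $\sum_j\zeta(\cdot-j)=1$, and put $u=(V+C_1)\zeta$. Then
$$
\sum_j\omega_ju(\cdot-j)=C_1+V+\sum_j(\omega_j-1)u(\cdot-j).
$$
For $a=1/(2C_1)$, the last sum is bounded by $1$. Up to a shift of the energy by $C_1$, we are in the situation of (a). ∎

### 7.3 The edge; Theorem 3.4

Write $H=H_\omega^\sharp$, and let $\mathcal E_b^\sharp$ be the error $\mathcal E_b$ for its potential. Fix a compact interval $I$ of positive length near which $\eta=1$. Take $r=\lfloor\epsilon T^{1/(d-1)}\rfloor$, where $\epsilon>0$ is fixed below.

*Step 1: choice of the energy.* We have $\eta(H[V+W_\omega])=\eta(H[W_\omega])=0$. Lemma 1.1(b), applied on each side of the edge, gives
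$$
\|\eta(H)\mathbf 1_{\{|x_1|\ge s\}}\|\le C_Ns^{-N}\qquad(s\ge1).\tag{7.4}
$$
Together with Lemma 1.1(c), this implies
$$\|\eta(H)\chi_j\|_2^2\le\|\eta(H)\chi_j\|_1\,\|\eta(H)\chi_j\|\le C_N\langle j_1\rangle^{-N}.$$
Hence $\mu(A)=\mathbb E\|\mathbf 1_A(H)\eta(H)\chi^\sharp\|_2^2$ is a finite measure. By (6.1) and Fubini's theorem,
$$\int_I\int(g_E-g_E^2)^2\,d\mu\,dE\le C/T .$$
Fix $E=E(T)\in I$ for which the inner integral is at most $C/(|I|T)$. This choice replaces the Wegner estimate.

On the spectrum of $H$ we have $(g_E-g_E^2)(1-\eta)=O(T^{-1})$. Each block lies in $r^{d-1}$ translates of the column. By stationarity along the edge,
$$
\mathbb E\big\|(g_E-g_E^2)(H)\mathbf 1_b\big\|\le C\epsilon^{(d-1)/2}+CT^{-1}\qquad\text{for all }b.\tag{7.5}
$$

*Step 2: a torus with two equivalent edges.* On $\{|x_1|<L/4\}$, define $U=V\mathbf 1_{\{x_1\ge0\}}+W_{\omega^L}$. Extend $U$ so that it is $L\mathbb Z^d$-periodic and invariant under the inversion $x\mapsto\frac L2e_1-x$.

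The potential $V$ is invariant under this inversion, since it is even and $L/2$ is an integer. Therefore there is a periodic $\widetilde W$ with $\|\widetilde W\|_\infty\le w$ such that
$$
U=V+\widetilde W\ \text{ on }\{0<x_1<L/2\},\qquad U=\widetilde W\ \text{ on }\{L/2<x_1<L\}.
$$

Let $S=S_E(U)$, with $T$ large. If $S$ were gapped, Lemma 6.3 would give
$$\operatorname{Ch}(S_E(V+\widetilde W))=\operatorname{Ch}(S)=\operatorname{Ch}(S_E(\widetilde W)),$$
contradicting Lemma 6.2. Thus $\|S^2-S\|>\frac3{16}$ for every $\omega$.

We now bound the same norm using (6.4). The inversion permutes the blocks and commutes with $S$, so it suffices to consider blocks in $\{|x_1|\le L/4\}$. There are two cases.

- If the interior of $\widetilde B_b$ does not meet $\{x_1=0\}$, then $U$ agrees on $\widetilde B_b$ with $V+\widetilde W$ or with $\widetilde W$. Lemma 6.2 gives $\|(S^2-S)\mathbf 1_b\|=o(1)$ as $T\to\infty$.
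- Otherwise, $U$ has the same law on $\widetilde B_b$ as the potential of $H$. Then (6.3) and (7.5) apply.

It follows that
$$
\tfrac3{16}\le C_0\Big(\sup_b\mathbb E\,\mathcal E_b^\sharp+\epsilon^{(d-1)/2}\Big)+o(1),
$$
with $C_0$ independent of $\epsilon$. Fix $\epsilon$ small. Then there is $\delta>0$ such that, for every large $T$, some block $b$ satisfies $\mathbb E\,\mathcal E^\sharp_b\ge\delta$.

*Step 3: moments.* Split $(B_b^+)^c$ into two parts. In the first, $x_1$ lies outside the projection of $B_b^+$ onto the first axis. Either this part or $B_b$ is contained in $\{|x_1|\ge r\}$. By (7.4), it contributes at most $C_Nr^{-N}$ to $\ell_b(t)$.

In the second part, $y$ is at distance at least $r$ from the projection of $B_b$. Estimating as in Step 3 of Section 7.1, with columns in place of unit cubes, Lemma 6.1 gives
$$
\delta\le CT\,r^{(d-1-p)/2}M_p^\sharp(\eta,T)^{1/2}+C_NTr^{-N}+o(1).
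$$
Take $N=d$, so that $Tr^{-N}\to0$. For large $T$ we conclude that
$$M_p^\sharp(\eta,T)\ge c\,r^{p-(d-1)}T^{-2}\ge c'\,T^{p/(d-1)-3}.\qquad∎$$
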